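\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Entire curves from meromorphic self-maps]
{Zariski dense entire curves from meromorphic self-maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

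\begin{abstract}
We prove that a compact K\"ahler manifold with a cohomologically hyperbolic
meromorphic self-map contains a Zariski dense entire curve, in accordance with
Campana's conjecture. No condition is imposed on the indeterminacy locus.
The same conclusion follows for quasi-projective varieties with a cohomologically
hyperbolic endomorphism. We also show that every dominant rational self-map of a
pseudo-Brody hyperbolic projective variety is birational. This settles the
non-invertible part of a problem of Javanpeykar and Xie.
\end{abstract}

\subjclass[2020]{Primary 32Q45; Secondary 32H50, 37F80}
\keywords{Entire curve, Dynamical degree, Unstable manifold, Pseudo-Brody hyperbolicity}

\maketitle
\tableofcontents

\section{Introduction}

Let $f\colon X\dashrightarrow X$ be a dominant meromorphic self-map of a compact
K\"ahler manifold $(X,\om)$ of dimension $k\ge1$. The \emph{dynamical degrees} of $f$ are
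\[
d_q=\lim_{n\to\infty}\delta_q(n)^{1/n},\qquad
\delta_q(n)=\int_X (f^n)^*\om^q\wedge\om^{k-q}\qquad(0\le q\le k).
\]
They are bimeromorphic invariants and form a log-concave sequence (see \cite{DS04,Gue05a}).
A self-map with large degree growth should force $X$ to contain many
\emph{entire curves}, that is, non-constant holomorphic maps $\C\to X$.
This expectation is part of the following conjecture.

\begin{conjecture}[Campana \cite{Cam04,CW23}]\label{conj:campana}
A compact K\"ahler manifold is special if and only if it contains a Zariski dense entire curve.
\end{conjecture}

We will not need the definition of a special manifold. Zariski dense entire curves
are known to exist, for instance, on tori, on rationally connected manifolds \cite{CW23},
and on elliptic and Kummer K3 surfaces \cite{BL00}. Self-maps with Zariski dense orbits
are another basic source of special manifolds (cf.\ \cite{AC08}).
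In this paper we construct the predicted curve for the following class of self-maps.

\begin{definition}
The map $f$ is \emph{cohomologically hyperbolic}, with \emph{peak} $p$, if
$d_p>d_q$ for all $q\ne p$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $X$ be a compact K\"ahler manifold of positive dimension that admits a
cohomologically hyperbolic dominant meromorphic self-map.
Then $X$ contains a Zariski dense entire curve.
\end{theorem}

The curve lies on the unstable manifold of a periodic point; Theorem~\ref{thm:unstable}
is the precise statement. It therefore stays in any invariant Zariski open set on which
$f$ is holomorphic, and we obtain a result for open varieties as well.

\begin{corollary}\label{cor:open}
Let $Y$ be a complex quasi-projective variety of positive dimension with a dominant
morphism $Y\to Y$ that is cohomologically hyperbolic on a smooth projective model.
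Then there is a holomorphic map $\C\to Y$ with Zariski dense image.
\end{corollary}

Unstable manifolds were used as entire curves by Bedford and Smillie for H\'enon maps
\cite{BS91} and by Cantat for surface automorphisms \cite{Can01}.
When $p=k$, the theorem follows from the existence of repelling periodic points
\cite{Gue05a}. For $p<k$, saddle points are obtained from hyperbolic invariant measures.
Such measures were predicted by Guedj \cite{Gue05b}. They have been constructed for
automorphisms \cite{DS05}, and for meromorphic maps under additional hypotheses such as
finite energy conditions \cite{BD05,DDG10,DTV10,LZ26}.
For projective $X$, Xie proved without such hypotheses that periodic points are Zariski
dense \cite{Xie24}, but his argument does not control the absolute values of their
multipliers. A criterion for the Zariski density of a given unstable manifold appears in
\cite{GT26}.

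The heart of our proof is Lemma~\ref{lem:growth}. It says that volumes still grow at a
rate close to $d_p$ when every approach to the indeterminacy locus is penalized.
It relies on Xie's recursive inequalities between pull-backs of an ample class \cite{Xie24}.
Matsuzawa showed that these inequalities confine the growth rate of the height along a
generic orbit to a finite set \cite{Mat24}. We prove a version of that principle in
several variables and apply it to weighted volumes.

Our second result concerns a finiteness problem. A complex projective variety is
\emph{pseudo-Brody hyperbolic} if its entire curves all lie in one proper Zariski closed
subset. By Lang's conjecture such a variety should be of general type, and so should have
only finitely many dominant rational self-maps. Javanpeykar and Xie proved the arithmetic
and algebraic analogues of this finiteness and left the analytic one open
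\cite[\S1.4]{JX22}. The finiteness consists of two assertions: every dominant rational
self-map is birational, and the birational group is finite. We prove the first.

\begin{theorem}\label{thm:noninv}
Let $X$ be a complex projective variety with a dominant rational self-map of degree at
least two. Then the union of the entire curves of $X$ is Zariski dense.
\end{theorem}

\begin{corollary}
Every dominant rational self-map of a pseudo-Brody hyperbolic projective variety of
positive dimension is birational and is not cohomologically hyperbolic.
\end{corollary}

\begin{remark}
We do not prove the second assertion, which is \cite[Conjecture 15.6]{Jav20}.
Our arguments do not cover birational maps whose largest dynamical degree occurs more than once.
\end{remark}

\noindent{\bf Convention.}
\begin{itemize}
\item Manifolds are connected and varieties are irreducible and reduced.
The Zariski closed subsets of $X$ are its closed analytic subsets.
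\item A function $u$ is \emph{$\eta$-psh} if it is quasi-plurisubharmonic and $\eta+dd^cu\ge0$.
\item We write $x_i=f^i(x)$, $\om_i=(f^i)^*\om$ and $\Om_n=\om_0+\dots+\om_n$.
\item We denote by $X_n\to X$ a composition of blow-ups with smooth centers on which
$f,\dots,f^n$ become holomorphic. Then $X_n$ is K\"ahler, and $\om_0,\dots,\om_n$ are
smooth closed semipositive forms on it. Integrals are computed on such a model.
\item The letters $C,c$ denote positive constants that may change from line to line.
\end{itemize}

\section{Weighted volume growth and invariant measures}

In this section we construct the invariant measure needed for Theorem~\ref{thm:main}.

\begin{definition}
A non-empty proper analytic subset $Z\subset X$ is \emph{admissible} if $f$ is holomorphic
and locally biholomorphic on $X\setminus Z$. For such a set we fix a function
$\psi\colon X\to[1,\infty]$ such that $-\psi$ is $\om$-psh and $\psi$ is comparable to
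$1+|\log\dist(\cdot,Z)|$. We take it of the form $c_1-c_2\log h$, with $h$ smooth on $X$
and vanishing exactly on $Z$ (see \cite[Lemma 2.1]{DP04}). We set
\[
\psi_i=\psi\circ f^i,\qquad S_n=\psi_0+\dots+\psi_{n-1},\qquad
U_n=\{x\mid x_0,\dots,x_{n-1}\notin Z\}.
\]
\end{definition}

For the rest of this section $f$ is cohomologically hyperbolic with peak $p$.
We put $d'=\max_{q\ne p}d_q$ and $\mu_q=d_q/d_{q-1}$.
Since $d_k\ge d_0=1$, we have $p\ge1$ and $d'\ge1$.

\begin{proposition}\label{prop:measure}
Let $0<\lambda<d_p$ and let $Z_0\subset X$ be a proper analytic subset.
There are an admissible set $Z\supset Z_0$ and an ergodic $f$-invariant probability measure
$\nu$ with $\int\psi\,d\nu<\infty$ and entropy $h(\nu)>\log\lambda$.
\end{proposition}

The proof compares a global lower bound for a weighted volume (Lemma~\ref{lem:growth})
with a local upper bound (Lemma~\ref{lem:local}). Both use the splitting inequality of
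Appendix~\ref{app:split}. Its unweighted case, Corollary~\ref{cor:mixed}, is the known estimate
\begin{equation}\label{eq:mixed}
\int\om_{j_1}\wedge\dots\wedge\om_{j_k}\le C\prod_{s=1}^k\delta_s(j_s-j_{s+1})
\qquad(j_1\ge\dots\ge j_k\ge j_{k+1}=0).
\end{equation}

Call a real polynomial $P=\sum_{j=0}^m c_jT^j$ \emph{big} if the class of $\sum c_j\om_j$
on $X_m$ contains a K\"ahler current. In that case Demailly's regularization \cite{Dem92}
gives a function $v_P\le0$ on $X_m$, smooth away from its logarithmic poles, and a proper
analytic subset $Z_P\subset X$ such that
\begin{equation}\label{eq:vP}
\sum c_j\om_j+dd^cv_P\ge0,\qquad |v_P|\le C\bigl(1+|\log\dist(\cdot,Z_P)|\bigr).
\end{equation}
The next lemma is a K\"ahler form of the inequalities of \cite{Xie24}.

\begin{lemma}\label{lem:big}
Suppose that $\lambda>0$ is not a product of $p$ of the numbers $\mu_1,\dots,\mu_k$,
repetitions allowed. Then there is a finite set $\mathcal P$ of big polynomials, containing
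$\Lambda-T$ and $\Lambda T-1$ for some $\Lambda>1$, such that $\lambda$ is not a product of
$p$ elements of
\[
E(\mathcal P)=\{\xi>0\mid P(\xi)\ge0\text{ for all }P\in\mathcal P\}.
\]
\end{lemma}

\begin{proof}
We use Popovici's theorem \cite{Pop16}: if $A,B$ are nef classes on a compact K\"ahler
$k$-fold and $A^k>kA^{k-1}B$, then $A-B$ contains a K\"ahler current.
It shows that $\Lambda-T$ and $\Lambda T-1$ are big for large $\Lambda$.

Let $\xi>0$ be different from all the $\mu_q$. Put $e_q=d_q\xi^{-q}$,
$A=\xi^{-m}\om_{2m}+\xi^m\om_0$ and $B=3\om_m$. By \eqref{eq:mixed},
\[
A^k\ge\max_q\xi^{m(k-2q)}\delta_q(2m),\qquad
A^{k-1}B\le C\sum_{q<k}\xi^{m(k-1-2q)}\delta_q(m)\delta_{q+1}(m).
\]
The $m$-th roots of the right-hand sides tend to $\xi^k\max e_q^2$ and
$\xi^k\max e_qe_{q+1}$. The second limit is smaller, because $e_q\ne e_{q+1}$ for all $q$.
So $P=\xi^{-m}T^{2m}-3T^m+\xi^m$ is big for large $m$, and $P(\xi)<0$.

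Choose an open neighborhood $O$ of $\{\mu_1,\dots,\mu_k\}$ such that $\lambda$ is not a
product of $p$ elements of $O$. Finitely many of the sets $\{P<0\}$ cover the compact set
$[\Lambda^{-1},\Lambda]\setminus O$. The resulting family has $E(\mathcal P)\subset O$.
\end{proof}

\begin{lemma}\label{lem:growth}
Let $\lambda\in(d',d_p)$ and $\mathcal P$ be as in Lemma~\ref{lem:big}, and let $Z$ be an
admissible set containing $Z_P$ for all $P\in\mathcal P$. Put
\[
V_t=V_t(\e)=\int e^{-\e S_t}\,\om_0^{k-p}\wedge\Om_t^p .
\]
Then $\limsup_{t\to\infty}\lambda^{-t}V_t(\e)>0$ for some $\e\in(0,1)$.
\end{lemma}

\begin{proof}
Suppose not. For each $\e$ let $n=n(\e)$ be a time at which $\lambda^{-t}V_t(\e)$ is maximal, so that
\begin{equation}\label{eq:max}
V_t\le\lambda^{t-n}V_n\qquad(t\ge0).
\end{equation}
As $\e\to0$, the number $V_t(\e)$ increases to the finite number $V_t(0)\ge\delta_p(t)$.
Since $\lambda<d_p$, it follows that $n(\e)\to\infty$. For a fixed integer $L\ge0$ write
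\[
\langle\Phi\rangle_L=\frac1{V_n}\int e^{-\e S_{n+L}}\,\om_0^{k-p}\wedge\Phi .
\]
Thus $\langle\Om_n^p\rangle_0=1$ and $\langle\Om_{n+L}^p\rangle_L\le\lambda^L$.

Given $N\ge1$, put $t=n-N$, $M=N+L$ and $\Psi=1+\e S_M\circ f^t$.
Let $\beta$ be a product of $q\le p$ forms among $\om_0,\dots,\om_M$.
Let $\phi,\zeta$ satisfy the hypotheses of Proposition~\ref{prop:split} on $X_M$,
with $A=e$, for every $R\ge1/\e$. We claim that
\begin{equation}\label{eq:basic}
\bigl\langle\Psi\,\Om_t^{p-q}\wedge(f^t)^*(\phi\beta)\bigr\rangle_L
\le C\lambda^{-N}\int\phi\,\beta\wedge(\om_0+\e^{-1}\zeta)^{k-q},
\end{equation}
with $C$ independent of $\e,N,L$. Indeed, on the set $\{l-1<\e S_M\circ f^t\le l\}$ we have
$\Psi e^{-\e S_{n+L}}\le(l+1)e^{1-l}e^{-\e S_t}$. Apply Proposition~\ref{prop:split} with
$w=e^{-\e S_t}$, $\eta=\e\Om_t$ and $R=l/\e$. The first integral on its right-hand side is
at most $(l+1)^qV_t$. Summing over $l\ge1$ and using \eqref{eq:max} gives \eqref{eq:basic}.

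Fix $\theta\in(d',\lambda)$. For $q<p$, \eqref{eq:mixed} gives
$\int\Om_M^q\wedge\om_0^{k-q}\le C\theta^M$. We also have
$\Om_{n+L}\le\Om_t+(f^t)^*\Om_M$. Hence \eqref{eq:basic} with $\phi=1$ and $\zeta=0$ yields
\begin{equation}\label{eq:tail}
\bigl\langle\Psi\,\Om_{n-N}\wedge\Om_{n+L}^{p-1}\bigr\rangle_L\le C\theta^L(\theta/\lambda)^N .
\end{equation}
So the remote past contributes little. We now use the degrees $d_q$ with $q>p$ to show that
there is also little mass very close to $Z$.

\begin{claim}\label{claim:prox}
Put $\Theta=\min(1,\e\psi_{n+L})+\e\sum_{j=-L}^{L-1}\psi_{n+j}$.
Then $\langle\Theta\,\Om_{n+L}^p\rangle_L\to0$ as $\e\to0$.
\end{claim}

\begin{proof}
We have $\Theta\le\Psi$ whenever $N\ge L$. By \eqref{eq:tail}, it suffices to prove the claim
with $\Om_{n+L}^p$ replaced by
\[
\om_{n+I}:=\om_{n+i_1}\wedge\dots\wedge\om_{n+i_p}
\]
for a fixed $I\in\Z^p$ with all $i_s\le L$. Fix $\tau\in(0,1)$. The set on which
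$\e\psi_{n+j}<\tau$ for all $|j|\le L$ contributes at most $(2L+1)\tau\lambda^L$.
Since $\tau$ is arbitrary, it remains to show that for each $|j|\le L$ the contribution of
$\{\e\psi_{n+j}\ge\tau\}$ tends to zero.

Let $\kappa$ be a smooth concave function on $[0,\infty)$ with $\kappa(0)=-1$,
$\kappa=0$ on $[1,\infty)$ and $0\le\kappa'\le2$. The function $h=\kappa(\e\psi/\tau)$ is
smooth on $X$, and $dd^ch\le(2\e/\tau)\om$. For large $N$ set
\[
\phi=\exp(N^2h\circ f^{N+j}),\qquad
\zeta=N^2(f^{N+j})^*\bigl((2\e/\tau)\om-dd^ch\bigr),\qquad \beta=\om_{N+I}.
\]
Then $\zeta\ge0$ and $\log\phi$ is $\zeta$-psh. Moreover $\phi\le1$, and $\phi\circ f^t=1$ on
$\{\e\psi_{n+j}\ge\tau\}$. For $R\ge1/\e$, the function $h$ is a $(2\e/\tau)$-Lipschitz
function of $\min(\psi,2R)$. By Lemma~\ref{lem:dist}(2), inequality \eqref{eq:basic}
therefore applies once $2N^2\e\le\tau$.

Expand its right-hand side, with $q=p$. As $\e\to0$ we have $\phi\to e^{-N^2}$ almost
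everywhere, so the integral without $\zeta$ tends to a limit that is at most $e^{-N^2}C^N$.
In the other integrals we use $\phi\le1$ and compute in cohomology. For $1\le s\le k-p$,
\[
\int\beta\wedge(\e^{-1}\zeta)^s\wedge\om_0^{k-p-s}
=(2N^2/\tau)^s\int\om_{N+I}\wedge\om_{N+j}^s\wedge\om_0^{k-p-s}\le CN^{2k}\theta^N .
\]
The last inequality follows from \eqref{eq:mixed} and $d_{p+s}<\theta$; here $C$ depends on
$I,j,\tau$ but not on $N$. The upper limit of the contribution as $\e\to0$ is thus at most
$C\lambda^{-N}(e^{-N^2}C^N+N^{2k}\theta^N)$. This tends to zero as $N\to\infty$.
\end{proof}

Choose a sequence $\e\to0$ along which all the limits
\[
a(I)=\lim\,\langle\om_{n+I}\rangle_L\qquad(I\in\Z^p,\ L\ge\max(0,i_1,\dots,i_p))
\]
exist. They do not depend on $L$, by Claim~\ref{claim:prox} and the inequality
$1-e^{-\e\psi_{n+L}}\le\Theta$. By \eqref{eq:max}, we have $a(i,\dots,i)\le\lambda^i$ for
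all $i\in\Z$. By \eqref{eq:tail} and $\langle\Om_n^p\rangle_0=1$, the function $a$ is not
identically zero.

Let $P=\sum_{j\le m}c_jT^j\in\mathcal P$, let $I=(i,J)\in\Z\times\Z^{p-1}$, and take $L$ large.
Let $\mathsf m$ be a smooth convex function with $\mathsf m(u)=\max(u,0)$ for $|u|\ge1$.
For $s\ge1$ the function $v_s=\mathsf m(v_P+s)-s$ is smooth on $X_m$, and
\[
v_P\le v_s\le0,\qquad dd^cv_s\ge-\mathsf m'(v_P+s)\sum c_j\om_j .
\]
On a sufficiently high model, apply Lemma~\ref{lem:ibp} with $v=v_s\circ f^{n+i}$,
$W=e^{-\e S_{n+L}}$, $\eta=\e\Om_{n+L}$ and $\Xi=\om_0^{k-p}\wedge\om_{n+J}$.
By \eqref{eq:vP} we have $|v|\le C\psi_{n+i}$. Letting $s\to\infty$, we get
\[
-\sum_jc_j\langle\om_{n+i+j}\wedge\om_{n+J}\rangle_L\le C\langle\Theta\,\Om_{n+L}^p\rangle_L .
\]
Claim~\ref{claim:prox} now gives $\sum_jc_j\,a(i+j,J)\ge0$. Since $a$ is symmetric, the same
holds in each variable. By Proposition~\ref{prop:cd}, $\lambda$ is a product of $p$ elements
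of $E(\mathcal P)$. This contradicts the choice of $\mathcal P$.
\end{proof}

The following lemma takes the place of Yomdin's theorem \cite{Yom87}, which requires bounded
derivatives.

\begin{lemma}\label{lem:local}
Let $Z$ be admissible and let $\e,\gamma\in(0,1)$. There are $r,C>0$ such that for all $n$
and all $z_0,\dots,z_n\in X$,
\[
\int_{\{\dist(x_i,z_i)\le r,\ 0\le i\le n\}}e^{-\e S_n}\,\Om_n^k\le Ce^{\gamma n}.
\]
\end{lemma}

\begin{proof}
Let $\rho$ be a smooth function on $X\times X$ comparable to $\dist^2$.
For $z\in X^{N+1}$ put $\rho_z(x)=\sum_{j=0}^N\rho(x_j,z_j)$.
Until $N$ is chosen below, all constants are independent of $N$ and $z$.
By \eqref{eq:mixed} there is $b\ge1$ such that
\begin{equation}\label{eq:total}
\int\Om_N^k\le e^{bN}\qquad(N\ge1).
\end{equation}
Apply Lelong's monotonicity formula to the closure of $\{(x_0,\dots,x_N)\}$ in a product of
charts centered at the $z_j$. It gives
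\[
\int_{\{\rho_z\le s\}}\Om_N^k\le Cs^ke^{bN}\qquad(s>0).
\]

Put $R_1=2bN/\e$ and $s_1=c\,e^{-2C_0R_1}$, where $C_0$ is the constant of
Lemma~\ref{lem:dist} and $c$ is small. Let $s\le s_1$, and suppose that $\{\rho_z\le s\}$
contains a point $x$ with $S_N(x)\le R_1$. Then the whole set is within distance
$e^{-C_0R_1}$ of $x$. By Lemma~\ref{lem:dist}(3), it lies in the ellipsoid
$\sum_j|Df^j(x)(y-x)|^2\le Cs$, and on it $\Om_N$ is comparable to the constant form defining
this ellipsoid. Its volume is therefore at most $Cs^k$. If there is no such point $x$, then
$e^{-\e S_N/2}\le e^{-bN}$ on the set. In both cases
\[
F(s):=\int_{\{\rho_z\le s\}}e^{-\e S_N/2}\,\Om_N^k\le Cs^k\qquad(s\le s_1).
\]
Put $R_0=b'N$ and $K=e^{R_0/2}$, with $b'=b'(\e)\ge2/\e$ so large that $Ks_1\ge e^N$.
The function $\phi_z=e^{-K\rho_z-\e S_N/2}$ satisfies
\begin{equation}\label{eq:block}
K^k\int\phi_z\,\Om_N^k=K^{k+1}\int_0^\infty e^{-Ks}F(s)\,ds
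\le C+Ce^{bN}\int_{e^N}^\infty u^ke^{-u}\,du\le C .
\end{equation}
Moreover $\log\phi_z$ is $CK\Om_N$-psh. By Lemma~\ref{lem:dist}(1) and (2), $\phi_z$ satisfies
the hypothesis of Proposition~\ref{prop:split} for every $R\ge R_0$, with a uniform $A$.

Write $n=t_0+mN$ with $0\le t_0<N$. Define $w_{t_0}=1$ and
\[
w_{t+N}=w_t\cdot\bigl(\phi_{(z_t,\dots,z_{t+N})}\,e^{-\e S_N/2}\bigr)\circ f^t,
\qquad M_t=\int w_t\,\Om_t^k .
\]
Then $\log w_t$ is $CK\Om_t$-psh. Expand $\Om_{t+N}^k\le(\Om_t+(f^t)^*\Om_N)^k$, and apply
Proposition~\ref{prop:split} on each of the sets $\{(l-1)R_0<S_N\circ f^t\le lR_0\}$.
Together with \eqref{eq:block}, this gives
\[
M_{t+N}\le C\sum_{l\ge1}e^{1-l}(lR_0K)^kK^{-k}M_t\le C(b'N)^kM_t .
\]
Fix $N$ with $C(b'N)^k\le e^{\gamma N/2}$. Then $M_n\le Ce^{\gamma n/2}$.
On the domain of integration in the lemma we have $w_n\ge e^{-\e S_n-CKr^2n}$.
It remains to choose $r$ with $CKr^2\le\gamma/2$.
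\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:measure}]
Choose $\lambda_1\in(\max(\lambda,d'),d_p)$ outside the finite set excluded in
Lemma~\ref{lem:big}, and $\gamma\in(0,1)$ with $\lambda_1e^{-\gamma}>\lambda$.
Lemma~\ref{lem:growth} gives $Z\supset Z_0$ and $\e$ such that
$\int e^{-\e S_n}\Om_n^k\ge c\lambda_1^n$ for infinitely many $n$.
By \eqref{eq:total}, the set $\{S_n>bn/\e\}$ contributes at most $1$.

Among the points whose orbit avoids $Z$ and which satisfy $S_n\le bn/\e$, choose a maximal
subset $E_n$ that is $r$-separated for the distance $\max_{i\le n}\dist(x_i,y_i)$.
By Lemma~\ref{lem:local}, $\#E_n\ge c(\lambda_1e^{-\gamma})^n$ for infinitely many $n$.

Regard orbits as points of the compact shift space $X^{\mathbb N}$.
Misiurewicz's argument \cite[Lemma 4.5.2]{KH95} shows that some weak limit of the measures
$\frac1{n\#E_n}\sum_{x\in E_n}\sum_{i<n}\delta_{(x_i,x_{i+1},\dots)}$
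is shift invariant and has entropy at least $\log\lambda_1-\gamma$.
Since $\psi$ is lower semicontinuous, its integral for this limit is at most $b/\e$.
The limit is therefore carried by true orbits in $X\setminus Z$, and we identify it with an
$f$-invariant measure on $X$. One of its ergodic components has the required properties.
\end{proof}

\section{Zariski dense unstable manifolds}

This section contains the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:open}.
The former is included in the following statement.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:unstable}
Let $f\colon X\dashrightarrow X$ be cohomologically hyperbolic with peak $p$, and let
$Z_0\subset X$ be a proper analytic subset.
\begin{enumerate}
\item There is a hyperbolic periodic point, with orbit outside $Z_0$, whose local unstable
manifold has dimension $p$ and is Zariski dense in $X$.
\item There is a meromorphic map $\C^p\dashrightarrow X$ with Zariski dense image that is a
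holomorphic immersion near $0$.
\item There is a Zariski dense entire curve in $X$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:subvar}
Let $Z$ be admissible and let $\nu$ be an ergodic invariant probability measure with
$\nu(Z)=0$ and $h(\nu)>\frac12\log(d_pd')$. Then every proper analytic subset of $X$ has
measure zero.
\end{lemma}

\begin{proof}
Otherwise, take an irreducible analytic set $V$ with $\nu(V)>0$, of minimal dimension $e<k$.
We have $e>0$ because $h(\nu)>0$. By recurrence, $\nu(V\cap f^{-n}V)>0$ for infinitely many
$n$. For these $n$, minimality gives $f^n(V\cap U_n)\subset V$.

By \cite[Theorem 1.1]{DS04}, there are smooth closed positive forms $T_i$ of bounded mass
whose limit dominates the current $[V]$. Their classes are bounded, so they have smooth
representatives bounded above by $C\om^{k-e}$. Let $\beta=\om_{j_1}\wedge\dots\wedge\om_{j_e}$,
where $n=j_0\ge j_1\ge\dots\ge j_e\ge j_{e+1}=0$. For $t\in\{0,n\}$, the map $f^t$ is locally
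biholomorphic on $U_n$ and $[V]\le(f^t)^*[V]$ there. Hence
\[
\int_{V\cap U_n}\beta\le\liminf_i\int\beta\wedge(f^t)^*T_i\le C\int\beta\wedge\om_t^{k-e}.
\]
Multiplying the two inequalities and using \eqref{eq:mixed}, we get
\[
\Bigl(\int_{V\cap U_n}\beta\Bigr)^2
\le C\prod_{s=0}^e\delta_s(j_s-j_{s+1})\,\delta_{s+k-e}(j_s-j_{s+1}).
\]
At most one of $s$ and $s+k-e$ is equal to $p$. It follows that
$\int_{V\cap U_n}\Om_n^e\le(d_pd')^{n/2}e^{o(n)}$.

Let $\gamma>0$. By Katok's entropy formula \cite{Kat80}, for small $r$ and large $n$ the set
$V\cap U_n$ contains $e^{(h(\nu)-\gamma)n}$ points that are $r$-separated up to time $n$.
By Lelong's inequality, as in Gromov's argument \cite{Gro03}, these points make disjoint
contributions of at least $cr^{2e}$ each to $\int_{V\cap U_n}\Om_n^e$, with $c$ independent
of $n$. Thus $h(\nu)\le\frac12\log(d_pd')$, a contradiction.
\end{proof}

We recall the Pesin charts of an ergodic invariant measure $\nu$ with $\int\psi\,d\nu<\infty$;
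see \cite[\S3]{DT08} and \cite[\S1]{DTN}. They exist for any dominant $f$.
The distinct Lyapunov exponents $\chi_1>\chi_2>\cdots$ of $\nu$ are finite.
Let $(\hat f,\hat\nu)$ be the natural extension, whose points are full orbits
$\hat x=(x_i)_{i\in\Z}$, and let $\gamma>0$. For almost every $\hat x$ there is a chart
$\Phi_{\hat x}$ centered at $x_0$, obtained from a fixed finite atlas by an affine change of
coordinates depending measurably on $\hat x$, with the following properties.
\begin{itemize}
\item The image of the ball of radius $2$ does not meet $Z$.
\item On this ball, $g_{\hat x}=\Phi_{\hat f\hat x}^{-1}\circ f\circ\Phi_{\hat x}$ is
holomorphic, fixes $0$, and satisfies $\|D^2g_{\hat x}\|\le\gamma$.
\item The matrix $Dg_{\hat x}(0)$ is block diagonal, and the singular values of its $i$-th
block lie in $[e^{\chi_i-\gamma},e^{\chi_i+\gamma}]$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:unstable}]
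(1) Take $Z$ and $\nu$ from Proposition~\ref{prop:measure}, with $\lambda=\sqrt{d_pd'}$.
We use a theorem of De Th\'elin \cite[Corollaire 2]{DT08}: if an ergodic measure integrates
the logarithm of the distance to the critical and indeterminacy sets and has entropy greater
than $\log d'$, then it has $p$ positive and $k-p$ negative exponents.
This applies to $\nu$. Choose $\chi>0$ with $|\chi_i|>2\chi$ for all $i$.

We follow Katok's closing argument \cite{Kat80,DTN}. Let $\B=\B^p\times\B^{k-p}$ be the product
of the unit balls. By a \emph{graph} we mean the graph of a $1$-Lipschitz holomorphic map
$\B^p\to\B^{k-p}$. Call a holomorphic map on $\B$ \emph{good} if it is sufficiently $C^1$-close
to a block diagonal linear map $(A,A')$ with $\|A^{-1}\|,\|A'\|\le e^{-\chi}$.
A good map sends a relatively compact part of any graph biholomorphically onto a graph.
The inverse of this biholomorphism contracts the coordinate in $\B^p$ by $e^{-\chi/2}$, and the
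graph transform contracts the uniform distance between graphs by $e^{-\chi/2}$.

Take $\gamma$ small. By separability, there is a set $G$ with $\hat\nu(G)>0$ on which the
transition maps $\Phi_{\hat y}^{-1}\circ\Phi_{\hat x}$ are as close to the identity as we wish.
Then the maps $g_{\hat y}$ are good, and they remain good after composition with such a
transition map. Choose $\hat x\in G$ and $m\ge1$ with $\hat f^m\hat x\in G$.
The map $\Phi_{\hat x}^{-1}\circ f^m\circ\Phi_{\hat x}$ is a composition of good maps, so its
graph transform has a fixed graph. Let $D\subset X$ be the image of this graph.
An inverse branch of $f^m$ contracts $D$ into a compact subset of itself.
Its fixed point $o$ is a hyperbolic periodic point with orbit outside $Z$, and $D$ is a local
unstable manifold of $o$.

Let $Y_n$ be the Zariski closure of $f^n(D\cap U_n)$. The set $D\cap U_n$ is connected and
contains $o$. So $Y_n$ is the Zariski closure of the germ of the unstable manifold at $f^n(o)$.
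In particular $Y_{n+m}=Y_n$, and $Y=\bigcup_nY_n$ is an analytic set.

For almost every $\hat y\in G$ there are infinitely many $n$ with $\hat f^{-n}\hat y\in G$.
For such an $n$, transform the graph $D$ along the orbit $y_{-n},\dots,y_0$, using the chart
$\Phi_{\hat x}$ at the starting point. The result is a graph in the chart $\Phi_{\hat y}$ whose
image lies in $Y_n$. The last $n-1$ maps fix the origin, so they take a graph through the origin
to a graph through the origin. Our graph therefore passes within $2e^{-\chi(n-1)/2}$ of the
origin. Letting $n\to\infty$, we see that $y_0\in Y$. Thus $\nu(Y)\ge\hat\nu(G)>0$.
By Lemma~\ref{lem:subvar}, $Y_n=X$ for some $n$, and $f^n(o)$ is the required point.

(2) Rename this point $o$, and let $D$ be its local unstable manifold.
By the Poincar\'e--Dulac theorem \cite[Appendix]{RR88}, there are a polynomial automorphism $H$
of $\C^p$, with $H^n\to0$ locally uniformly, and a biholomorphic germ
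$\xi_0\colon(\C^p,0)\to(D,o)$ such that $f^m\circ\xi_0\circ H=\xi_0$.
On any ball centered at $0$ and for $n$ large, the formula
\begin{equation}\label{eq:xi}
\xi=f^{mn}\circ\xi_0\circ H^n
\end{equation}
defines a meromorphic map equal to $\xi_0$ near $0$. These maps glue to the required map on $\C^p$.

(3) By interpolation, there is a holomorphic map $g\colon\C\to\C^p$ with dense image.
The meromorphic map $\xi\circ g$ is holomorphic, because its source is a curve.
The closure of its image contains a neighborhood of $o$ in $D$, so the image is Zariski dense.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:open}]
Let $X$ be a smooth projective compactification of the smooth locus of $Y$, and let $Z_0$ be its
boundary. The germ $\xi_0$ above takes values in $Y$. Since the self-map is a morphism of $Y$,
\eqref{eq:xi} defines a holomorphic map $\C^p\to Y$. We conclude as in (3).
\end{proof}

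\section{Non-invertible maps and pseudo-Brody hyperbolicity}

We turn to Theorem~\ref{thm:noninv}. Here $f$ need not be cohomologically hyperbolic.

\begin{lemma}\label{lem:koenigs}
Let $Z$ be admissible and let $\nu$ be an ergodic invariant probability measure with
$\int\psi\,d\nu<\infty$ and $\chi_1>0$. Then $\nu$-almost every point lies on an entire curve.
\end{lemma}

\begin{proof}
This is Koenigs' linearization along a backward orbit. Take Pesin charts with $\gamma$ so small
that $a=e^{\chi_1+\gamma}+\gamma$ and $b=e^{\chi_1-\gamma}$ satisfy $1<b$ and $a<b^2$.
The maps $g_n=g_{\hat f^{-n}\hat x}$ are $a$-Lipschitz on the unit ball.
Choose a unit vector $v_0$ in the first block and define $v_n$ by $Dg_n(0)v_n=v_{n-1}$.
Then $|v_n|\le b^{-n}$. For $|z|\le r$ and $n\ge j$ put
\[
h_{j,n}(z)=g_{j+1}\circ\dots\circ g_n(zv_n).
\]
As long as the points involved lie in the unit ball, we have
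$|h_{j,n+1}-h_{j,n}|\le\gamma r^2a^{n-j}b^{-2n}$, and hence
$|h_{j,n}(z)-zv_j|\le Cr^2b^{-2j}$. By induction on $n$, these points do lie in the unit ball
for all $n\ge j\ge j_0(r)$.

So $h_{j,n}$ converges to a holomorphic map $h_j$ with $h_j(0)=0$, $h_j'(0)=v_j$ and
$g_{j+1}\circ h_{j+1}=h_j$. The maps $f^j\circ\Phi_{\hat f^{-j}\hat x}\circ h_j$ extend
holomorphically to $\{|z|<r\}$ and agree near $0$. Letting $r\to\infty$, we obtain an entire
curve through $x_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noninv}]
We may replace $X$ by a resolution of singularities and assume that it is not uniruled.
Then $K_X$ is pseudo-effective \cite{BDPP13}. Hence there are volume forms of mass at most $1$
that are locally of the shape $e^{\varphi}|dz_1\wedge\dots\wedge dz_k|^2$, with
$\varphi\not\equiv-\infty$ plurisubharmonic. Let $\mathcal M$ be the set of these forms.
By the mean value inequality their densities are uniformly bounded.
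Their regularized supremum is thus a form $\sigma=e^u\om^k$ with $u$ quasi-plurisubharmonic.
It is Tsuji's supercanonical volume form \cite{Tsu11}, in the version of \cite{BeDe12}.

Let $d\ge2$ be the degree of $f$. If $\sigma'\in\mathcal M$, then $d^{-1}f^*\sigma'\in\mathcal M$,
because plurisubharmonic functions extend across the indeterminacy locus, which has codimension
at least two. Almost everywhere, $\sigma$ is the supremum of a countable subset of $\mathcal M$.
Therefore $f^*\sigma\le d\cdot\sigma$. The two sides have the same mass, so they are equal.
It follows that $\sigma$ is a finite invariant measure and that
\[
\log\frac{f^*\om^k}{\om^k}=\log d+u-u\circ f\qquad\text{almost everywhere}.
\]

Let $Z$ be any admissible set. Since $u$ is bounded above, both $u$ and $\psi$ are
$\sigma$-integrable. Hence almost every ergodic component $\nu$ of $\sigma$ integrates $\psi$,
and the sum of its exponents, counted with multiplicity, is $\frac12\log d>0$.
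By Lemma~\ref{lem:koenigs}, some entire curve is not contained in $Z$.
Every proper Zariski closed subset lies in an admissible set, so the theorem follows.
\end{proof}

\appendix

\section{A splitting inequality}\label{app:split}

In this appendix $f$ is any dominant meromorphic self-map and $Z$ is admissible.
Constants depend only on $X,\om,f,\psi$, and derivatives are read in a fixed finite atlas.

\begin{lemma}\label{lem:dist}
There is a constant $C_0$ with the following property. Let $N\ge1$, $S_N(x)\le R$ and
$\dist(x,y)\le e^{-C_0R}$. Then $y\in U_N$, and for $0\le j\le N$ we have
\begin{enumerate}
\item $\dist(x_j,y_j)\le e^{-R}$;
\item $|\min(\psi(x_j),2R)-\min(\psi(y_j),2R)|\le e^{-R}$;
\item $\|Df^j(y)Df^j(x)^{-1}-1\|\le1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the \L ojasiewicz inequality (cf.\ \cite[\S3]{DT08}), the norms of $Df$, $(Df)^{-1}$ and
$D^2f$ are at most $e^{C\psi(z)}$ on the ball of radius $e^{-C\psi(z)}$ about any $z\notin Z$.
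Note that $N\le R$. By the chain rule, the norms of $Df^j$, $(Df^j)^{-1}$ and $D^2f^j$ are at
most $e^{C'R}$ on the ball of radius $e^{-C'R}$ about $x$. The function $\min(\psi,2R)$ is
$e^{C'R}$-Lipschitz. Any sufficiently large $C_0$ now works.
\end{proof}

\begin{lemma}\label{lem:ibp}
On a compact complex manifold, let $\eta$ be a smooth closed semipositive $(1,1)$-form, and let
$\Xi$ be a smooth closed positive form of bidimension $(1,1)$.
If $\log W$ is $\eta$-psh and $v\le0$ is smooth, then
\[
\int W\,dd^cv\wedge\Xi\le\int|v|\,W\,\eta\wedge\Xi .
\]
\end{lemma}

\begin{proof}
We have $dd^cW\ge-W\eta$. This is clear when $\log W$ is smooth, and it follows in general by
local regularization. Now use $\int W\,dd^cv\wedge\Xi=\int v\,dd^cW\wedge\Xi$.
\end{proof}

\begin{proposition}\label{prop:split}
Let $t\ge0$, $N\ge1$ and $R\ge1$. Let $\alpha$ be a product of $k-q$ forms among
$\om_0,\dots,\om_t$, and let $\beta$ be a product of $q$ forms among $\om_0,\dots,\om_N$.
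Let $\eta$ and $\zeta$ be smooth closed semipositive $(1,1)$-forms on $X_t$ and $X_N$.
Suppose that $\log w$ is $\eta$-psh, that $\log\phi$ is $\zeta$-psh, and that
$\phi(x)\le A\phi(y)$ for all $x,y$ as in Lemma~\ref{lem:dist}. Then
\[
\int_{\{S_N\circ f^t\le R\}}w\,\alpha\wedge(f^t)^*(\phi\beta)
\le CA\int w\,\alpha\wedge(\om_t+R\eta)^q\int\phi\,\beta\wedge(\om_0+R\zeta)^{k-q}.
\]
\end{proposition}

\begin{proof}
We approximate the diagonal as in \cite{DP04}. Let $E$ be the exceptional divisor of the blow-up
of $X\times X$ along the diagonal, and let $\bar\om$ be the product K\"ahler form.
Choose a Hermitian metric on $\mathcal O(E)$ and a constant $C_1$ such that, with
$\tau=\log|s_E|^2\le0$, the form $\kappa=C_1\bar\om+dd^c\tau$ extends from the complement of $E$
to a K\"ahler form on the blow-up.

Let $r=c\,e^{-C_0R}$ with $c$ small. Let $\mathsf m$ be a smooth convex function with
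$\mathsf m(s)=\max(s,0)$ for large $|s|$, and with $\mathsf m',\mathsf m''>0$ on a large fixed
interval. The function $v=\mathsf m(\tau-2\log r)+2\log r-C$ is smooth on $X\times X$ and
satisfies $-C'R\le v\le0$. Moreover
\[
\sigma:=C_1\bar\om+dd^cv\ge\mathsf m'\kappa+\mathsf m''\,d\tau\wedge d^c\tau\ge0 .
\]
In a chart, let $u$ be the difference of the two coordinates. The function $\tau-\log|u|^2$ and
the form $dd^c\log|u|^2$ extend smoothly to the blow-up. Hence
\[
|u|^{-2}dd^c|u|^2=dd^c\log|u|^2+d\log|u|^2\wedge d^c\log|u|^2\le C(\kappa+d\tau\wedge d^c\tau).
\]
On the shell $r/2\le|u|\le r$, the function $\tau-2\log r$ is bounded independently of $r$.
So $\sigma\ge c\,r^{-2}dd^c|u|^2$ there.

Pull $\sigma$ back to $X_t\times X_N$ by $(x,y)\mapsto(x_t,y_0)$, and set
\[
\mathcal I=\int_{X_t\times X_N}w(x)\phi(y)\,\alpha(x)\wedge\beta(y)\wedge\sigma^k .
\]
Fix a chart. By Fubini's theorem, $\mathcal I$ is at least a constant times the average, over $u$
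in the shell, of the integral of $w\phi\,\alpha\wedge\beta$ on the slice $\{y_0=x_t+u\}$.
Where $S_N(x_t)\le R$, we have $\phi(x_t)\le A\phi(x_t+u)$, and Lemma~\ref{lem:dist}(3) gives
$\om_j(x_t)\le C\om_j(x_t+u)$ for $j\le N$. Summing over the charts, we see that the left-hand
side of the proposition is at most $CA\,\mathcal I$.

On the other hand, apply Lemma~\ref{lem:ibp} with $W=w\phi$ to each of the $k$ factors $\sigma$
in turn. This gives
\[
\mathcal I\le C\int w(x)\phi(y)\,\alpha(x)\wedge\beta(y)\wedge
\bigl((\om_t+R\eta)(x)+(\om_0+R\zeta)(y)\bigr)^k .
\]
For reasons of bidegree, only one term of the binomial expansion survives, and it is the product
in the statement.
\end{proof}

\begin{corollary}[cf.\ \cite{DS04,Xie24}]\label{cor:mixed}
Inequality \eqref{eq:mixed} holds.
\end{corollary}

\begin{proof}
Take $w=\phi=1$ and $\eta=\zeta=0$, and let $R\to\infty$.
With $t=j_q$ and $\alpha=\om_0^{k-q}\wedge\om_t$, we get
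\[
\int\om_{j_1}\wedge\dots\wedge\om_{j_q}\wedge\om_0^{k-q}
\le C\delta_q(j_q)\int\om_{j_1-j_q}\wedge\dots\wedge\om_{j_{q-1}-j_q}\wedge\om_0^{k-q+1}.
\]
The result follows by induction on $q$.
\end{proof}

\section{Positive solutions of recursive inequalities}

For a function $a$ on $\Z^p$ write $(T_sa)(I)=a(I+e_s)$, where $e_1,\dots,e_p$ is the standard
basis, and put $\mathbf 1=e_1+\dots+e_p$. The following reduction to exponential solutions is in
the spirit of the Choquet--Deny theorem \cite{CD60}.

\begin{proposition}\label{prop:cd}
Let $\mathcal P$ be a set of real polynomials containing $\Lambda-T$ and $\Lambda T-1$.
Let $a\colon\Z^p\to[0,\infty)$ be a non-zero function with $P(T_s)a\ge0$ for all
$P\in\mathcal P$ and all $s$. Suppose that $\lambda>0$ and $a(t\mathbf 1)\le\lambda^t$ for all
$t\in\Z$. Then $\lambda=\xi_1\cdots\xi_p$ for some $\xi_1,\dots,\xi_p\in E(\mathcal P)$.
\end{proposition}

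\begin{proof}
Every non-negative solution $b$ of the inequalities satisfies $\Lambda^{-1}b\le T_sb\le\Lambda b$.
So $a$ is positive, and the solutions with $b(0)=1$ form a compact convex subset of $\R^{\Z^p}$.
For $0<\tau<1$, the series
\[
a_\tau(I)=\sum_{t\in\Z}\tau^{|t|}\lambda^{-t}a(I+t\mathbf 1)
\]
converges. It is a solution, and
$\tau\lambda a_\tau\le T_1\cdots T_p\,a_\tau\le\tau^{-1}\lambda a_\tau$.
Taking a limit of $a_\tau/a_\tau(0)$ as $\tau\to1$, we see that the compact convex set
$\mathcal K$ of normalized solutions with $T_1\cdots T_p\,b=\lambda b$ is non-empty.

By the Schauder--Tychonoff theorem, the continuous self-map $b\mapsto T_1b/b(e_1)$ of
$\mathcal K$ has a fixed point. So for some $\xi_1>0$, the set
$\{b\in\mathcal K\mid T_1b=\xi_1b\}$ is non-empty. It is again compact, convex and stable under
the normalized shifts. Repeating the argument with $T_2,\dots,T_p$, we find in $\mathcal K$ a
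function $b(I)=\xi_1^{i_1}\cdots\xi_p^{i_p}$. Then $\xi_1\cdots\xi_p=\lambda$, and
$P(\xi_s)\ge0$ for all $P$ and $s$.
\end{proof}

\end{document}
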